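\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathcal K}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\girth}{girth}

\begin{document}
\title{Ramanujan Graphs of Girth Beyond $\frac43\log_q n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The bipartite Ramanujan graphs of Lubotzky, Phillips and Sarnak and of Margulis have girth $\frac43\log_q n+O(1)$. We show that Ramanujan graphs can do better. For every prime power $q$ we give an explicit infinite family of $(q+1)$-regular bipartite Ramanujan graphs of girth at least $\frac32\log_q n-2$, and of girth at least $\frac85\log_q n-2$ when $q$ is a cube. The Ramanujan property comes from an exact path-counting identity between a higher-rank Ramanujan digraph and the fixed subgraph of an involution.
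\end{abstract}
\maketitle

\section{Introduction}

A $(q+1)$-regular graph on $n$ vertices has girth at most $2\log_q n+O(1)$, and its second eigenvalue is at least $2\sqrt q-o(1)$. The graphs of \cite{LPS,Mar} attain the spectral bound and have girth $\frac43\log_q n+O(1)$. In this paper we construct graphs which attain the spectral bound and have larger girth. We begin with the cubic case of Theorem~\ref{thm:main} below.

\begin{theorem}\label{thm:cubic}
Let $m\ge3$, and let $\eta\in\overline{\F}_2^{\times}$ be such that $\eta+\eta^{-1}$ has degree $m$ over $\F_2$. For each of the three roots $a\in\F_8$ of $a^3+a+1$, put
\[
g_a=\begin{pmatrix}a&a^{-1}&0\\0&a^2&a^{-2}\\ \eta a^{-4}&0&a^4\end{pmatrix}.
\]
Let $G$ be the group generated by the matrices $g_ag_b^{-1}$. Let $X$ be the bipartite graph whose sides are $G$ and the coset $Gg_a$, in which $x\in G$ is joined to the three matrices $xg_a$. Then $X$ is a connected cubic graph on $n<2^{8m+1}$ vertices, and:
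\begin{itemize}
\item (Spectrum) Every adjacency eigenvalue $\lambda\ne\pm3$ satisfies $|\lambda|\le2\sqrt2$.
\item (Girth) Every cycle has length at least $12m$.
\end{itemize}
\end{theorem}

Here is the background. A connected $(q+1)$-regular graph is \emph{Ramanujan} if all its adjacency eigenvalues other than $\pm(q+1)$ lie in $[-2\sqrt q,2\sqrt q]$. Such graphs have optimal almost-diameter and, up to periodicity, exhibit cutoff (\cite{LP,Sar}). Golubev and Kamber (\cite{GK}) derived both properties for expanders from the Sarnak--Xue density property, and showed that this property amounts to having \emph{few} cycles of length up to $2\log_q n$. They point out that it is unknown whether a Ramanujan graph can have \emph{no} cycles up to nearly that length, and that the best known constant is $\frac43$. This constant is exact for the graphs of \cite{LPS}, by \cite{BB}, and the variants in \cite{Chiu,Mor} do not improve it.

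\begin{theorem}\label{thm:main}
Let $r$ be a prime power and let $m\ge3$. There are explicit bipartite $(q+1)$-regular Ramanujan graphs $X$ with the following parameters:
\begin{enumerate}
\item $q=r$, with $n<2r^{8m}$ vertices and $\girth(X)\ge12m>\frac32\log_q n-2$.
\item $q=r^3$, with $n<2r^{15m}$ vertices and $\girth(X)\ge8m>\frac85\log_q n-2$.
\end{enumerate}
\end{theorem}

In the language of \cite{GK}, these graphs have injectivity radius $\frac34\log_q n-O(1)$ and $\frac45\log_q n-O(1)$ or more, in place of $\frac23\log_q n$. We do not reach the girth constant $2$, and that question remains open.

For graphs with no spectral condition, the constant $\frac43$ was recently broken. Explicit regular graphs of girth $\frac85\log_q n-O(1)$ are constructed in a 2026 work that we know only through its statement in \cite[Lemma 5]{KR}, where it is cited as [Dou26]. We do not improve on that constant. Our construction may overlap with that one, and we make no claim of priority for the girth estimate of Section~\ref{sec:graphs}. The contribution of this paper is that such girth is compatible with the exact Ramanujan bound.

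\subsection*{The Path-Counting Identity}

Our graphs come from unitary groups of division algebras of degree $3$ and $4$ over a rational function field. The algebras are those of Cartwright and Steger (\cite{CS}), which also underlie the Ramanujan complexes of \cite{LSV}. Over number fields, unitary groups have been used to construct Ramanujan bigraphs (\cite{Bal,EFMP}) and Ramanujan complexes (\cite{DMZ}). We work in positive characteristic, at a place where the group is ramified (wildly so in Theorem~\ref{thm:cubic}) or is not quasi-split. We therefore prove directly the one comparison that we need, and use no theorem on automorphic forms of unitary groups.

In Section~\ref{sec:count} we define a finite directed graph $Y$ with an involutive automorphism $\iota$. The graph $Y$ is a geodesic flow on a Ramanujan complex, as in \cite{LLP}, so its spectrum is controlled by Lafforgue's theorem. Let $Z$ be the subgraph of vertices and edges fixed by $\iota$. It contains the two-step non-backtracking walk on a cover of $X$. A subgraph does not usually inherit spectral bounds, but this one does.

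\begin{theorem}\label{thm:count}
For every $j\ge1$, the number of closed walks of length $2j$ in $Z$ equals the number of walks $x_0\to\dots\to x_j$ in $Y$ with $x_0=\iota(x_j)$. That is, the adjacency operators satisfy
\[
\tr A_Z^{2j}=\tr\big(A_Y^j\,\iota\big).
\]
\end{theorem}

This is a base change identity in the tradition of Shintani descent. The local ideas go back to Kottwitz's treatment of unit elements (\cite{Kot}) and to Labesse's elementary functions (\cite{Lab}). In our situation they can be assembled into a global bijection.

\subsection*{Structure of the Paper}

In Section~\ref{sec:graphs} we construct the graphs and bound their size and girth. Section~\ref{sec:prelim} collects what we need about lattice chains and automorphic representations of division algebras. In Section~\ref{sec:count} we prove Theorem~\ref{thm:count}, and in Section~\ref{sec:proof} we deduce Theorem~\ref{thm:main} and Theorem~\ref{thm:cubic}. Section~\ref{sec:size} gives graphs of nearly prescribed size.

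\section{Graphs from Twisted Polynomials}\label{sec:graphs}

We treat the two cases together. Let $d\in\{3,4\}$ and use the following data, where $\tau$ is defined below.
\[
\begin{array}{c|cccc}
 & q & k & s & h\\ \hline
d=3 & r & \F_r & 1 & 1\\
d=4 & r^3 & \F_{r^2} & r & 1+\tau
\end{array}
\]
Put $Q=|k|$, so that $Q^{d-1}=q^2$, and let $\F$ be the extension of $k$ of degree $d$. Let $R=\F[\tau,\tau^{-1}]$ be the ring of twisted Laurent polynomials, with $\tau a=a^Q\tau$ for $a\in\F$. It is a domain with center $k[y,y^{-1}]$, where $y=\tau^d$. Its ring of fractions $B$ is a division algebra of degree $d$ over $E=k(y)$. We write $\Nrd$ for the reduced norm.

For a place $w\ne0,\infty$ of $E$, the completion $R_w$ of $R$ is the ring of $d\times d$ matrices over the integers of $E_w$. At $0$ and $\infty$ the algebra $B$ remains a division algebra, with valuation rings $R_0=\F[[\tau]]$ and $R_\infty=\F[[\tau^{-1}]]$. An element of $B$ which lies in every $R_w$ belongs to $\F$. Let $v$ be the place $y=1$, let $O$ be the ring of integers of $E_v$, and let $\varpi=1-y$. We have $\Nrd(1-\tau)=\varpi$ and $\Nrd h=\varpi^{d-3}$.

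The rule $\theta(a\tau^i)=\tau^{-i}a^s$ defines an anti-automorphism of $B$. If $d=3$ it is an involution. If $d=4$ then $\theta^2(b)=\tau b\tau^{-1}$ and $\theta(h)=\tau^{-1}h$. In both cases
\[
b^*=h^{-1}\theta(b)h
\]
is an involution of $B$. Its restriction $c\mapsto\bar c$ to $E$ sends $y$ to $y^{-1}$, and $R_w^*=R_{\bar w}$ for $w\ne v$. The fixed field $K\subset E$ is a rational function field over $\F_r$. If $d=3$ then $K=\F_r(y+y^{-1})$, and $E/K$ ramifies exactly at $y=\pm1$. If $d=4$ then $E=K\F_{r^2}$ is unramified over $K$.

Identify $R_v$ with the endomorphisms of $\Lambda=O^d$. By the Skolem--Noether theorem, $\theta$ is the adjoint map of a perfect sesquilinear pairing $(\,,)$ on $\Lambda$. Then $*$ is the adjoint map of $\ip{x}{x'}=(x,hx')$. By Hilbert's Theorem 90, $e\ip{\,}{}$ is hermitian for some $e\in E_v^\times$. We can take $e$ to be a unit. For $d=4$ this holds because $E_v/K_v$ is unramified. For $d=3$, the determinant of a hermitian matrix lies in $K_v$, so $e$ has even valuation. After scaling, we may therefore assume that $\ip{\,}{}$ is hermitian.

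Write $L^\vee$ for the dual of a lattice $L\subset E_v^d$. Suppose that $\varpi L^\vee\subset L\subset L^\vee$. We call $L$ \emph{large} if $L^\vee/L$ has length $d-3$, and \emph{small} if it has length $d-1$. Since $\Lambda^\vee=h^{-1}\Lambda$, the lattice $\Lambda$ is large. Join a large lattice $L$ to a small lattice $M$ when $M\subset L$. In that case $L/M$ has length one.

\begin{lem}\label{lem:tree}
This graph is a $(q+1)$-regular forest.
\end{lem}

\begin{proof}
If $L$ is large, then $L/\varpi L^\vee$ is a non-degenerate space of dimension $3$, symmetric for $d=3$ and hermitian for $d=4$. The neighbors $M$ of $L$ correspond to its isotropic lines $\ell$: the images of $M$ and $\varpi M^\vee$ are $\ell^\perp$ and $\ell$.

If $M$ is small, then $M^\vee/M$ is a non-degenerate space of dimension $d-1$ for the form $\varpi\ip{\,}{}$. It is skew-hermitian for $d=4$. It is alternating for $d=3$, because $\ip xx\in K_v$ has even valuation. The neighbors $L$ of $M$ correspond to its isotropic lines $\ell=L/M$, and $\ell^\perp=L^\vee/M$.

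Each of these spaces has $q+1$ isotropic lines. (For a symmetric form in characteristic $2$, they are the lines in a plane.) Distinct isotropic lines are never orthogonal, since the dimension is at most $3$. So if $M\ne M'$ are neighbors of $L$, and $L\ne L'$ are neighbors of $M'$, then
\[
L=M+\varpi M'^\vee,\qquad M'^\vee=L^\vee+L',\qquad \ip{L}{L'}=\varpi^{-1}O.
\]
As $\varpi L^\vee\subset M$, this gives $L=M+\varpi L'$.

Now let $L_0\supset M_1\subset L_1\supset M_2\subset\cdots$ be a non-backtracking path. We claim that $\ip{L_0}{L_j}=\varpi^{-j}O$. This holds for $j=0,1$. The inductive step follows from $L_j=M_j+\varpi L_{j+1}$ and $M_j\subset L_{j-1}$. In particular $L_j\ne L_0$ for $j>0$.
\end{proof}

Let $T$ be the component of $\Lambda$.

\begin{lem}\label{lem:generators}
There are $g_0,\dots,g_q\in\F^\times+\F^\times\tau$ such that the lattices $g_i\Lambda$ are the neighbors of $\Lambda$, and $\theta(g_i)hg_i$ does not depend on $i$.
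\end{lem}

\begin{proof}
The space $\Lambda/\varpi\Lambda$ is one-dimensional over $\F$. So $\F^\times$ acts transitively on its non-zero $k$-linear forms, and on its hyperplanes. Since $(1-\tau)\Lambda$ has colength one, the neighbors of $\Lambda$ are of the form $g_i\Lambda$ with $g_i=a_i(1-\tau)$ and $a_i\in\F^\times$. Let $\ell_i$ be the corresponding isotropic lines.

Modulo $\varpi$, the form $\ip{g_ix}{g_ix'}$ is a pull-back of the form on the line $\ell_i^\perp/\ell_i$. These lines are all isometric: for $d=3$ and $r$ odd by Witt's theorem, and otherwise because there is only one isometry class. Hence
\[
\ip{g_ix}{g_ix'}\equiv\lambda\,\overline{\varphi_i(x)}\,\varphi_i(x')\pmod\varpi
\]
for non-zero linear forms $\varphi_i$ and a single $\lambda\in k^\times$. Multiplying $g_i$ on the right by an element of $\F^\times$, we arrange that $\varphi_i=\varphi_0$. The elements $\theta(g_i)hg_i$ are then congruent modulo $\varpi$. They are $\F$-linear combinations of $\tau^{-1},\dots,\tau^{d-2}$, which are independent modulo $\varpi$. So they are equal.
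\end{proof}

Fix any such $g_0,\dots,g_q$, and define the group
\[
\Gamma=\{\gamma\in B:\ \gamma^*\gamma=1,\ \ \gamma\in R_w\text{ for all }w\ne v,\ \ \gamma T=T\}.
\]
It contains the central subgroup $\mu=\{c\in k:c\bar c=1\}$.

\begin{lem}\label{lem:transitive}
The group $\Gamma$ is generated by $\mu$ and the elements $g_ig_j^{-1}$. The quotient $\Gamma/\mu$ acts simply transitively on the large vertices of $T$, and also on the small ones.
\end{lem}

\begin{proof}
An element $a\in\Gamma$ which fixes $\Lambda$ lies in every $R_w$, so $a\in\F$. The equation $\theta(a)ha=h$ then says that $a^{s+1}=1$, that is, $a\in\mu$.

The reduced norm of $g_i$ is linear in $y$ and vanishes at $v$. So $g_i$ is a unit in $R_w$ for $w\ne v,\infty$, and all the $g_i$ have the same valuation at $\infty$. By Lemma~\ref{lem:generators}, $g_ig_j^{-1}$ is unitary, and it maps $g_j\Lambda$ to $g_i\Lambda$. Thus $g_ig_j^{-1}\in\Gamma$.

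For fixed $i$, the $q+1$ lattices $g_ig_j^{-1}\Lambda$ are neighbors of $g_i\Lambda$. They are distinct, since $g_jg_l^{-1}\notin\mu$ for $j\ne l$. So they are all the neighbors of $g_i\Lambda$. As $T$ is connected, this proves generation and transitivity. Finally, if $\gamma$ fixes $g_0\Lambda$ then $\gamma\Lambda=g_0g_j^{-1}\Lambda$ for some $j$. Hence $\gamma\in\mu g_0g_j^{-1}$, which forces $j=0$.
\end{proof}

Choose a place of $K$ of degree $m\ge3$. Let $N\in k[y]$ be the product of the monic irreducible polynomials above it. Then $\deg N=2m$ for $d=3$, and $\deg N=m$ for $d=4$. Let $\Gamma(N)$ be the group of $\gamma\in\Gamma$ with $\gamma\equiv1\bmod N$, and put
\[
X=\Gamma(N)\backslash T.
\]
By Lemma~\ref{lem:transitive}, the sides of $X$ are two copies of $\Gamma/\mu\Gamma(N)$, and $x$ in the first copy is joined to the elements $xg_ig_0^{-1}$ in the second.

\begin{prop}\label{prop:girth}
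The graph $X$ is connected, bipartite and $(q+1)$-regular. It has fewer than $2r^{(d^2-1)m}$ vertices, and its girth is at least $2d\deg N$.
\end{prop}

\begin{proof}
The group $\Gamma(N)$ meets $\mu$ trivially, so it acts freely on $T$. Let $1\ne\gamma\in\Gamma(N)$ move a large vertex $L$ by distance $2j$. Then $(L+\gamma L)/L$ has length at most $j$, and $(\gamma-1)L\subset L+\gamma L$. So $\Nrd(\gamma-1)$ has a pole of order at most $j$ at $v$. It has no other poles, and it is divisible by $N^d$. It is non-zero, because $B$ is a division algebra. Counting zeros and poles gives $j\ge d\deg N$.

The group $\Gamma/\Gamma(N)$ embeds in the unitary group of $R/NR$, which is $\GL_d(r^m)$ or $\mathrm U_d(r^m)$. For $\gamma\in\Gamma$, the function $\Nrd\gamma$ is a unit away from $v$. It is therefore a constant, and lies in $\mu$. So $[\Gamma:\mu\Gamma(N)]$ is at most the order of $\mathrm{SL}_d(r^m)$ or $\mathrm{SU}_d(r^m)$, and both are less than $r^{(d^2-1)m}$.
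\end{proof}

\section{Preliminaries on Chains and Automorphic Representations}\label{sec:prelim}

A \emph{chain} is a sequence $C=(L_i)_{i\in\Z}$ of lattices in $E_v^d$ such that $L_{i+1}$ has colength one in $L_i$ and $L_{i+d}=\varpi L_i$. The dual chain is $C^\vee=(L^\vee_{3-d-i})_{i\in\Z}$. The self-dual chains correspond to the edges $(L,M)$ of the forest, by
\[
(L_0,L_1,L_2,L_3)=(L,\ M,\ \varpi M^\vee,\ \varpi L^\vee).
\]
Let $C_0$ be the chain of the edge $(\Lambda,g_0\Lambda)$. Its stabilizer $I$ in $\GL_d(E_v)$ is an Iwahori subgroup. Put $\iota(x)=(x^*)^{-1}$. Then $(xC_0)^\vee=\iota(x)C_0$ and $\iota(I)=I$. So $xC_0$ is self-dual if and only if $x^*x\in I$.

We say that $xC_0$ and $x'C_0$ are \emph{in position} $w$ if $x^{-1}x'\in IwI$. We use the following standard facts about the affine Weyl group (\cite{IM}). If $w$ has length $l(w)$, then $|IwI/I|=Q^{l(w)}$. If $l(ww')=l(w)+l(w')$, then $C,C''$ are in position $ww'$ if and only if there is a chain $C'$ with $C,C'$ in position $w$ and $C',C''$ in position $w'$. This chain $C'$ is unique.

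Choose vectors $e_i$, with $e_{i+d}=\varpi e_i$, such that the $i$-th lattice of $C_0$ is spanned by the $e_l$ with $l>i$. Let $w'$ be the affine permutation that exchanges $e_1$ and $e_3$, and let $w''$ exchange $e_{3-d}$ and $e_1$. Then $t=w'w''$ is diagonal:
\[
te_1=\varpi^{-1}e_1,\qquad te_3=\varpi e_3,\qquad te_i=e_i\ \text{ for }i\not\equiv1,3\bmod d.
\]
We have $l(w')=3$, $l(w'')=\binom{d-1}2$ and $l(t^j)=2(d-1)j$ for $j\ge0$. Hence $l(t)=l(w')+l(w'')$ and $|It^jI/I|=q^{4j}$.

\begin{lem}\label{lem:flow}
We have $\iota(ItI)=ItI$. The chains of two edges $(L,M)$ and $(L',M')$ are in position $t$ if and only if $M,L,M',L'$ is a non-backtracking path.
\end{lem}

\begin{proof}
Two chains are in position $w'$ when they agree at all $i\not\equiv1,2\bmod d$ and give opposite flags in $L_0/L_3$. They are in position $w''$ when they agree at all $i\equiv1,2\bmod d$ and give opposite flags in $L_{2-d}/L_1$. Duality preserves both conditions, so it preserves position $t$.

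Distinct isotropic lines are not orthogonal. Thus two edges are in position $w'$ exactly when they share only their large vertex, and in position $w''$ exactly when they share only their small vertex. If two self-dual chains are in position $t$, then the intermediate chain is self-dual by uniqueness. The claim follows.
\end{proof}

Let $I_0$ be the centralizer of $t$ in $I$. It is the unit group of an $O$-order of block diagonal matrices, with blocks of sizes $1$, $d-2$ and $1$. The next lemma is well known.

\begin{lem}\label{lem:contraction}
For $j\ge1$, every $\gamma\in It^jI$ is conjugate under $I$ to an element of $t^jI_0$.
\end{lem}

\begin{proof}
Write $I=I_+I_0I_-$, where conjugation by $t$ contracts $I_+$ and conjugation by $t^{-1}$ contracts $I_-$. Then $It^jI=I_+t^jI_0I_-$. Let $P_\pm$ be the corresponding opposite parabolic subgroups.

The compact set $\Omega=IP_-/P_-=I_+P_-/P_-$ satisfies $\gamma\Omega\subset\Omega$. Since $\gamma^i\in It^{ij}I$, the set $\gamma^i\Omega$ is an $I$-translate of $t^{ij}\Omega$. So these nested sets shrink to a point, which is fixed by $\gamma$. After conjugating by $I_+$, we get $\gamma\in P_-$. The same argument for $\gamma^{-1}$ shows that a further conjugation by $I_-$ puts $\gamma$ in $P_+$ as well. Finally, $P_+\cap P_-\cap It^jI=t^jI_0$.
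\end{proof}

Let $B_{\mathbb A}^\times$ be the idele group of $B$, and let $c$ be an idele of $E$ of non-zero degree. The space $B^\times\backslash B^\times_{\mathbb A}/c^\Z$ is compact. By an automorphic representation we mean an irreducible summand of its $L^2$ space. The following result is the deep input of the paper. It is also what lies behind \cite{LSV}.

\begin{theorem}\label{thm:lafforgue}
Let $\pi$ be an automorphic representation whose component $\pi_0$ at the place $y=0$ is one-dimensional. Then $\pi_v$ is tempered or one-dimensional.
\end{theorem}

\begin{proof}
By \cite[Theorem 3.2]{BR}, there is a discrete automorphic representation $\Pi$ of $\GL_d$ over $E$ with $\Pi_v=\pi_v$, such that the character of $\Pi_0$ agrees with that of $\pi_0$, up to sign, on regular elliptic elements. By \cite[Th\'eor\`eme VI.10]{Laf}, all local components of a unitary cuspidal representation are tempered. By \cite{MW}, if $\Pi$ is neither cuspidal nor one-dimensional, then $d=4$ and $\Pi$ is the Langlands quotient of $\sigma|\cdot|^{1/2}\times\sigma|\cdot|^{-1/2}$, with $\sigma$ unitary cuspidal on $\GL_2$.

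We exclude this case. Standard modules form a basis of the Grothendieck group which is compatible with cuspidal supports (\cite{Zel}), and properly induced ones have zero character on regular elliptic elements. So $\Pi_0$ has the same cuspidal support as the discrete series matching $\pi_0$ under the local Jacquet--Langlands correspondence. That discrete series is a unitary twist of the Steinberg representation, whose exponents are $\pm\frac12,\pm\frac32$. But $\sigma_0$ is tempered, so the exponents of $\Pi_0$ have absolute value at most $1$.
\end{proof}

\section{Equality of the Two Path Counts}\label{sec:count}

Let $N'=(y+1)N$ if $d=3$ and $r$ is odd, and let $N'=N$ otherwise. Define $\K=\prod_w\K_w$ by
\[
\K_v=I,\qquad \K_w=1+N'R_w\ \text{ for }w\mid N',\qquad \K_w=R_w^\times\ \text{ otherwise}.
\]
The involution $\iota$ extends to $B^\times_{\mathbb A}$ and preserves $\K$. We regard $\GL_d(E_v)$ as a subgroup of $B^\times_{\mathbb A}$.

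Let $\widetilde Y$ be the set of cosets $x\K$ with $|\Nrd x|=1$. We often write $x$ for $x\K$. Draw an edge $x\to x'$ when $x^{-1}x'\in\K t\K$. By Section~\ref{sec:prelim}, there is exactly one walk of length $j$ from $x$ to $x'$ if $x^{-1}x'\in\K t^j\K$, and there is none otherwise.

The group $B^\times$ acts freely on $\widetilde Y$. Indeed, if $b\in B^\times$ lies in $x\K x^{-1}$, then $\Nrd(b-1)$ has no poles and vanishes at $N$, so $b=1$. The quotient
\[
Y=B^\times\backslash\widetilde Y
\]
is a finite directed graph, possibly with multiple edges. By Lemma~\ref{lem:flow}, $\iota$ is an automorphism of $Y$. Let $Z$ be the subgraph of fixed vertices and fixed edges.

Concretely, the image of $x$ is fixed when $x^*Hx\in\K$ for some $H\in B^\times$. This $H$ is unique, since the action is free. The image of an edge is fixed when the same $H$ works for both of its ends. An element $b\in B^\times$ sends the pair $(H,x)$ to $(\iota(b)Hb^{-1},bx)$.

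\begin{lem}\label{lem:eigenvalues}
Every eigenvalue $\lambda$ of $A_Y$ satisfies $|\lambda|\le q^2$ or $\lambda=q^4$.
\end{lem}

\begin{proof}
The set $Y$ is a union of components of the graph defined in the same way on $B^\times\backslash B^\times_{\mathbb A}/c^\Z\K$. So $\lambda$ is an eigenvalue of $\sum_{x\in ItI/I}\pi_v(x)$ on a unit $I$-fixed vector $\varphi$, where $\pi$ is an automorphic representation with $\K$-fixed vectors. The subgroup $R_0^\times$ is normal with cyclic quotient in the local group at $y=0$. So $\pi_0$ is one-dimensional, and Theorem~\ref{thm:lafforgue} applies.

If $\pi_v$ is one-dimensional then $\lambda=q^4$, since $\det t=1$. If $\pi_v$ is tempered, its matrix coefficients are bounded by a multiple of the Harish-Chandra function (\cite{CHH}). At $t^j$ this function is at most $j^{O(1)}Q^{-l(t^j)/2}=j^{O(1)}q^{-2j}$, up to a constant. Hence
\[
|\lambda|^j=q^{4j}\,|\ip{\pi_v(t^j)\varphi}{\varphi}|\ll j^{O(1)}q^{2j}
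\]
for all $j\ge1$, and $|\lambda|\le q^2$.
\end{proof}

Fix $j\ge1$. For $\gamma\in B^\times$, define
\begin{align*}
\Xi_\gamma&=\{x\in\widetilde Y:\ x^{-1}\gamma x\in\K t^{2j}\K\},\\
\mathcal A_\gamma&=\{(H,x)\in B^\times\times\Xi_\gamma:\ \gamma^*H\gamma=H,\ \ x^*Hx\in\K\},\\
\mathcal B_\gamma&=\{(\delta,x)\in B^\times\times\widetilde Y:\ \iota(\delta)\delta=\gamma,\ \ x^*\delta x\in\K t^j\K\}.
\end{align*}
The centralizer $B^\times_\gamma$ acts on $\mathcal A_\gamma$ and $\mathcal B_\gamma$ by the rule above.

\begin{lem}\label{lem:classes}
Summing over the conjugacy classes of $B^\times$, we have
\[
\tr A_Z^{2j}=\sum_\gamma|B^\times_\gamma\backslash\mathcal A_\gamma|,\qquad
\tr\big(A_Y^j\,\iota\big)=\sum_\gamma|B^\times_\gamma\backslash\mathcal B_\gamma|.
\]
Moreover, if $(\delta,x)\in\mathcal B_\gamma$ then $\gamma^*\delta\gamma=\delta$ and $x\in\Xi_\gamma$.
\end{lem}

\begin{proof}
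A closed walk of length $2j$ in $Z$ lifts to a walk from some $x$ to $\gamma x$, and a single $H$ works for all its vertices. Uniqueness of $H$ gives $\gamma^*H\gamma=H$. Conversely, let $(H,x)\in\mathcal A_\gamma$. The automorphism $x'\mapsto H^{-1}\iota(x')$ of $\widetilde Y$ fixes $x$ and $\gamma x$, so it fixes the unique walk of length $2j$ between them. This proves the first formula.

A walk counted by the second trace lifts to a walk from $\delta^{-1}\iota(x)$ to $x$, for a unique $\delta\in B^\times$. Such a walk exists exactly when $x^*\delta x\in\K t^j\K$. Sorting by $\gamma=\iota(\delta)\delta$ gives the second formula. The identity $\gamma^*\delta\gamma=\delta$ is immediate. Finally,
\begin{equation}\label{eq:norm}
x^{-1}\gamma x=\iota(x^*\delta x)\cdot(x^*\delta x)\in\K t^{2j}\K.\qedhere
\end{equation}
\end{proof}

We now fix $\gamma$ for which $\mathcal A_\gamma$ or $\mathcal B_\gamma$ is non-empty. By Lemma~\ref{lem:contraction}, at $v$ the element $\gamma$ has one eigenvalue of valuation $-2j$, one of valuation $2j$, and $d-2$ eigenvalues that are units. Its reduced characteristic polynomial is a power of an irreducible polynomial, and it has a simple root. Hence $F=E(\gamma)$ is a separable maximal subfield of $B$, and $B_\gamma^\times=F^\times$. The function $\Nrd\gamma$ is a unit everywhere and is congruent to $1$ modulo $N$, so $\Nrd\gamma=1$.

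Let $H\in B^\times$ be any solution of $\gamma^*H\gamma=H$. The map $f\mapsto\bar f=H^{-1}f^*H$ extends the conjugation of $E$ and sends $\gamma$ to $\gamma^{-1}$. So it is an automorphism of $F$ of order two, which does not depend on $H$. Thus
\begin{equation}\label{eq:adjoint}
f^*H=H\bar f
\end{equation}
for every such $H$ and every $f\in F$, and likewise for the adeles of $F$. Let $F_0$ be the fixed field.

\begin{lem}\label{lem:idele}
There are $a\in F^\times$ with $a=\gamma\bar a$, and an idele $z$ of $F$ with $|z|=1$, such that $\alpha=az\bar z$ satisfies
\begin{equation}\label{eq:half}
x^{-1}\alpha x\in\K t^j\K\quad\text{and}\quad x^{-1}\gamma\alpha^{-1}x\in\K t^j\K\qquad\text{for all }x\in\Xi_\gamma.
\end{equation}
\end{lem}

\begin{proof}
We first construct an idele $\alpha=\gamma\bar\alpha$ satisfying \eqref{eq:half}, one place $u$ of $K$ at a time. Let $O_u$ be the ring of integers of $E\otimes_KK_u$.

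\emph{Places below $N'$.} Either $u$ is unramified in $E$, or $r$ is odd. So there is $e\in O_u$ with $e+\bar e=1$. Take $\alpha_u=e+\bar e\gamma=1+\bar e(\gamma-1)$. Then $\alpha_u=\gamma\bar\alpha_u$. For $x\in\Xi_\gamma$, the element $x^{-1}\alpha_ux$ is congruent to $1$ modulo $N'$, because $x^{-1}\gamma x$ is.

\emph{Other places not below $v$.} Here $u$ is unramified in $E$. The ring $O_u[\gamma]$ is finite over $O_u$ and contains $\gamma^{-1}$, so it is stable under conjugation. It is a quadratic Galois extension of its fixed subring, which is semilocal. By Hilbert's Theorem 90 for semilocal rings, it has a unit $\alpha_u$ with $\alpha_u=\gamma\bar\alpha_u$. For $x\in\Xi_\gamma$ and $w$ above $u$, conjugation by $x^{-1}$ maps $O_u[\gamma]$ into $R_w$. So it maps $\alpha_u$ into $R_w^\times$.

\emph{The place $v$.} Decompose $F\otimes_EE_v=E_v\times F'\times E_v$ according to the valuations $-2j,0,2j$ of the eigenvalues of $\gamma$. Conjugation exchanges the outer factors and preserves $F'$. The element $\rho=(\varpi^{-1},1,\bar\varpi)$ satisfies $\rho\bar\rho=1$. Therefore
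\[
\gamma=\rho^{2j}\,(\varepsilon,\gamma',\bar\varepsilon^{-1}),\qquad\varepsilon\in O^\times,\quad\gamma'\bar\gamma'=1.
\]
There is a unit $\alpha'$ of $O[\gamma']$ with $\alpha'=\gamma'\bar\alpha'$. For $d=4$ this follows as in the previous case. For $d=3$ we have $F'=E_v$, and the equation $\Nrd\gamma=1$ shows that $\alpha'=\bar\varepsilon(\varpi/\bar\varpi)^j$ works. So does its product with any unit of $K_v$. Put $\alpha_v=\rho^j(\varepsilon,\alpha',1)$, so that $\alpha_v=\gamma\bar\alpha_v$.

Let $x\in\Xi_\gamma$. By Lemma~\ref{lem:contraction} we can choose its representative so that $x_v^{-1}\gamma x_v\in t^{2j}I_0$. The three factors above then correspond to the three blocks of $I_0$. Hence $x_v^{-1}\alpha_vx_v$ and $x_v^{-1}\gamma\alpha_v^{-1}x_v$ both lie in $t^jI_0$. This proves \eqref{eq:half}. Note also that $|\alpha|=1$.

By Hilbert's Theorem 90, choose $a_0\in F^\times$ with $a_0=\gamma\bar a_0$. Then $\beta=\alpha/a_0$ is an idele of $F_0$ with $|\beta|=1$. By class field theory, $F_0^\times$ and the norms $z\bar z$ generate a subgroup of index two in the ideles of $F_0$. We claim that $\beta$ can be taken in this subgroup.

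If $d=4$, then $F/F_0$ is a constant field extension. The subgroup consists of the ideles of even degree, so it contains $\beta$. If $d=3$, then $F'=E_v$ is a completion of $F$, and it is ramified over the corresponding completion $K_v$ of $F_0$. So some unit of $K_v$ is not a local norm, and multiplying $\alpha'$ by it changes the class of $\beta$. This proves the claim.

Write $\beta=bz\bar z$ with $b\in F_0^\times$, and put $a=a_0b$. Since $|z|=|\bar z|$, we have $|z|=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
By Lemma~\ref{lem:classes}, it is enough to show that
\[
(H,x)\longmapsto(Ha,zx)
\]
is a bijection from $\mathcal A_\gamma$ to $\mathcal B_\gamma$, since it commutes with the action of $F^\times$. Note that $z\Xi_\gamma=\Xi_\gamma$. Also, by \eqref{eq:adjoint}, whenever $\gamma^*H\gamma=H$ we have
\begin{equation}\label{eq:product}
(zx)^*(Ha)(zx)=(x^*Hx)(x^{-1}\alpha x).
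\end{equation}

Let $(H,x)\in\mathcal A_\gamma$ and $\delta=Ha$. Uniqueness of $H$ gives $H^*=H$. So $\delta^*=H\bar a$ and $\iota(\delta)\delta=a/\bar a=\gamma$. By \eqref{eq:half} and \eqref{eq:product}, $(\delta,zx)\in\mathcal B_\gamma$. The map is clearly injective.

Conversely, let $(\delta,x')\in\mathcal B_\gamma$, and put $H=\delta a^{-1}$ and $x=z^{-1}x'$. By Lemma~\ref{lem:classes}, $\gamma^*H\gamma=H$ and $x\in\Xi_\gamma$. Let $g=x'^*\delta x'\in\K t^j\K$. By \eqref{eq:norm},
\[
\iota(g)\cdot g=x^{-1}\gamma x=(x^{-1}\gamma\alpha^{-1}x)\cdot(x^{-1}\alpha x).
\]
All four factors lie in $\K t^j\K$. A walk of length $2j$ in $\widetilde Y$ is determined by its ends, so the two factorizations have the same midpoint. This means that $\K g=\K x^{-1}\alpha x$. By \eqref{eq:product}, $x^*Hx\in\K$, and so $(H,x)\in\mathcal A_\gamma$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main} and Theorem~\ref{thm:cubic}}\label{sec:proof}

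\begin{proof}[Proof of Theorem~\ref{thm:main}]
Proposition~\ref{prop:girth} gives the size and girth of $X$. It remains to bound the eigenvalues.

The involution $\iota$ commutes with $A_Y$. So $\tr(A_Y^j\iota)$ is a sum of terms $\pm\lambda^j$, where $\lambda$ runs over the eigenvalues of $A_Y$ and the signs do not depend on $j$. The sequences $(\lambda^j)_{j\ge1}$, for distinct non-zero $\lambda$, are linearly independent. By Theorem~\ref{thm:count}, every non-zero eigenvalue of $A_Z^2$ is therefore an eigenvalue of $A_Y$. By Lemma~\ref{lem:eigenvalues},
\begin{equation}\label{eq:gap}
A_Z\text{ has no eigenvalue in the interval }(q,q^2).
\end{equation}

Let $X'=\Gamma(N')\backslash T$, which is a finite cover of $X$. An edge of $T$ has chain $xC_0$, with $x\in\GL_d(E_v)$ and $x^*x\in I$. It thus gives a vertex of $Z$, with $H=1$. Two edges give the same vertex when they are related by some $b\in B^\times$ with $b^*b=1$ and $b\in\K_w$ for all $w\ne v$. Such a $b$ preserves $T$, so this is the case exactly when they are related by $\Gamma(N')$. In this way the edges of $X'$ form a set of vertices of $Z$.

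Orient the edges of $X'$ from small to large. By Lemma~\ref{lem:flow}, the out-neighbors in $Z$ of such an edge are precisely the edges reached from it by two non-backtracking steps. So $A_Z$ is block triangular, and one diagonal block is the two-step non-backtracking operator of $X'$.

Suppose that $X$ has an eigenvalue $\lambda$ with $2\sqrt q<\lambda<q+1$. Write $\lambda=\xi+q/\xi$ with $\sqrt q<\xi<q$, and lift an eigenfunction to a function $f$ on $X'$. On directed edges define $\psi(x,x')=\xi f(x')-f(x)$. Then $\psi\ne0$, since $\xi>1$, and
\[
\sum_{x''\sim x',\ x''\ne x}\psi(x',x'')=(\xi\lambda-q)f(x')-\xi f(x)=\xi\,\psi(x,x').
\]
By this equation, $\psi$ cannot vanish on all the edges directed from small to large. Its restriction to those edges shows that $\xi^2$ is an eigenvalue of $A_Z$, contradicting \eqref{eq:gap}. Since $X$ is connected and bipartite, it is Ramanujan.
\end{proof}

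\begin{proof}[Proof of Theorem~\ref{thm:cubic}]
Take $d=3$ and $r=2$, so that $\F=\F_8$ and $\mu$ is trivial. If $a^3+a+1=0$, then $g=a+a^{-1}\tau$ has reduced norm $\varpi$, and
\[
\theta(g)g=\tau^{-1}+(a^2+a^{-1})+\tau=\tau^{-1}+1+\tau.
\]
The product of this element with $1-\tau$ is $\tau^{-1}\varpi$, so it has rank one modulo $\varpi$. Thus the form has rank one on the plane $g\Lambda/\varpi\Lambda$, which means that $g\Lambda$ is a neighbor of $\Lambda$. If two such elements $g,g'$ give the same lattice, then $gg'^{-1}$ is unitary and lies in every $R_w$, so $g=g'$. Hence these three elements are as in Lemma~\ref{lem:generators}.

Take the place of $K$ given by the minimal polynomial of $\eta+\eta^{-1}$. Map $R$ to $3\times3$ matrices by
\[
a\mapsto\operatorname{diag}(a,a^2,a^4),\qquad\tau\mapsto\begin{pmatrix}0&1&0\\0&0&1\\ \eta&0&0\end{pmatrix}.
\]
This sends $a+a^{-1}\tau$ to $g_a$. Its kernel is generated by the minimal polynomial of $\eta$. A unitary element which is congruent to $1$ at a place $w$ is also congruent to $1$ at $\bar w$. So the kernel of the induced map on $\Gamma$ is $\Gamma(N)$. By Lemma~\ref{lem:transitive}, the graph in the statement is $\Gamma(N)\backslash T$, and Theorem~\ref{thm:main} applies.
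\end{proof}

\section{Graphs of Nearly Prescribed Size}\label{sec:size}

The sizes in Theorem~\ref{thm:main} form a sparse set. The gaps can be filled by covers, at the cost of an additive constant in the girth.

\begin{cor}
Let $q$ be a prime power. Put $\kappa=\frac85$ if $q$ is a cube, and $\kappa=\frac32$ otherwise. For every $\epsilon>0$ and every large enough $n$, there is a bipartite $(q+1)$-regular Ramanujan graph with between $n$ and $(1+\epsilon)n$ vertices, whose girth is at least $\kappa\log_q n-O_{q,\epsilon}(1)$.
\end{cor}

\begin{proof}
Take $X$ as in Theorem~\ref{thm:main}, with $m$ maximal subject to $2r^{(d^2-1)m}\le\epsilon n$. Then $|X|\le\epsilon n$ and $\girth(X)\ge\kappa\log_q n-O_{q,\epsilon}(1)$. By Hall, Puder and Sawin (\cite{HPS}), a bipartite Ramanujan graph has a Ramanujan cover of every degree. A cover of degree $\lceil n/|X|\rceil$ has the required size, and its girth is at least that of $X$.
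\end{proof}

\end{document}
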